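\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sO}{\mathscr O}
\newcommand{\MY}{\mathrm{MY}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\piorb}{\pi_1^{\mathrm{orb}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
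\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\title[Uniformization of minimal log canonical pairs]{Equality in the Miyaoka--Yau inequality and uniformization of log canonical pairs of arbitrary numerical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a projective log canonical pair of dimension $n$ with standard coefficients, such that $K_X+\Delta$ is nef of numerical dimension $\nu$. We prove a Miyaoka--Yau inequality adapted to $\nu$ and determine all cases of equality. They are the pairs whose klt locus is a finite quotient of a principal $(\CC^*)^k$-bundle over an abelian scheme over a ball quotient of finite volume, the abelian scheme being constant unless $\nu=1$. The orbifold universal cover of the klt locus is then $\B^\nu\times\CC^{n-\nu}$, and $K_X+\Delta$ is semiample.
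\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Yau's theorem, the vanishing of one Chern number decides whether a projective manifold with ample canonical class is covered by the ball $\B^n$, and whether one with numerically trivial canonical class is covered by $\CC^n$. Claudon, Graf and Guenancia \cite[Thms.~A and~B]{CGG} proved both statements for klt pairs with standard coefficients.

These two cases are the extreme values of the numerical dimension. We treat all of its values, and at the same time we allow log canonical singularities, so that the space to be uniformized need not be compact.

\begin{setup}\label{setup}
Let $(X,\Delta)$ be a complex projective lc pair of dimension $n\ge2$, with $\Delta=\sum(1-\frac1{m_i})\Delta_i$ and $m_i\in\{2,3,\dots,\infty\}$. Assume that $L:=K_X+\Delta$ is nef, of numerical dimension $\nu$. Let $U\subset X$ be the locus where the pair is klt, and put
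\[ \MY(X,\Delta):=2(\nu+1)\,\tilde c_2(X,\Delta)-\nu\,\tilde c_1^{\,2}(X,\Delta). \]
\end{setup}

The orbifold Chern classes are defined in Section~\ref{sec:gen}. They are the usual ones for klt or dlt pairs, and in general they can be computed on any dlt modification.

\begin{thm}[Miyaoka--Yau inequality]\label{ineq}
In Setup~\ref{setup}, let $H$ be an ample divisor. There is $\ep_0>0$ such that
\begin{equation}\label{eq:MY}
\MY(X,\Delta)\cdot A^{n-2}\ge0
\end{equation}
for $A=L+\ep H$ and every rational $0<\ep<\ep_0$. If $\nu\le1$, then $A$ may be any ample $\Q$-divisor.
\end{thm}

Our main result describes the case of equality. For orbi-\'etale covers and orbifold universal covers we follow \cite[\S2]{CGG}.

\begin{bigthm}[Uniformization of minimal lc pairs]\label{main}
In Setup~\ref{setup}, let $A$ be as in Theorem~\ref{ineq}. The following are equivalent.
\begin{enumerate}
\item Equality holds in \eqref{eq:MY}.
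\item $\MY(X,\Delta)\cdot A'^{\,n-2}=0$ for every ample divisor $A'$.
\item The pair $(U,\Delta|_U)$ has a finite orbi-\'etale Galois cover $U'$ with morphisms
\[ U'\longrightarrow\cA\longrightarrow B=\B^b/\Gamma, \]
where $\Gamma\subset\mathrm{PU}(b,1)$ is a torsion-free lattice, $\cA\to B$ is an abelian scheme which is constant if $b\ge2$, and $U'\to\cA$ is a principal $(\CC^*)^k$-bundle.
\end{enumerate}
If these conditions hold, then $b=\nu$, the divisor $K_X+\Delta$ is semiample, and the orbifold universal cover of $(U,\Delta|_U)$ is $(\B^\nu\times\CC^{n-\nu},\emptyset)$.
\end{bigthm}

Any of the three stages in (3) may have dimension zero. If the pair is klt and $L$ is ample, the choice $H=L$ gives \cite[Thm.~A]{CGG}.

\subsection*{The flat case}
For $\nu=0$ we obtain an extension of the projective case of \cite[Thm.~B]{CGG} to all lc Calabi--Yau pairs with standard coefficients.

\begin{cor}[Uniformization of log Calabi--Yau pairs]
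In Setup~\ref{setup}, assume $K_X+\Delta\equiv0$ and let $H$ be ample. Then $\tilde c_2(X,\Delta)\cdot H^{n-2}\ge0$. Equality holds if and only if $(U,\Delta|_U)$ has a finite orbi-\'etale cover which is a principal $(\CC^*)^k$-bundle over an abelian variety.
\end{cor}

\begin{exa}
Let $X$ be the projective cone over a polarized abelian variety and $\Delta$ the divisor at infinity. Then $K_X+\Delta\sim0$, and $U$ is a $\CC^*$-bundle whose fundamental group is a Heisenberg lattice. Equality holds, although no finite \'etale cover of $U$ is a semi-abelian variety. Similarly, elliptic modular surfaces, with the singular fibres as boundary, show that $\cA$ need not be constant when $\nu=1$.
\end{exa}

\subsection*{Earlier work}
The closest result for intermediate $\nu$ is M\"uller's \cite[Thm.~A]{Mul}. He found the inequality \eqref{eq:MY} for klt varieties with $\Delta=0$ and $\nu\ge2$, and showed that equality characterizes the quasi-\'etale quotients of products of an abelian variety and a compact ball quotient. Klt varieties with $\nu\le2$ are treated in \cite{LT,IM,IMM}, and those of general type in \cite{GKPT}. Guenancia and Taji \cite{GT} proved a Miyaoka--Yau inequality for minimal dlt pairs. Non-compact ball quotients, which belong to the case $\nu=n$, have been characterized among log smooth pairs \cite{Den} and stacks \cite{CCP}, and among lc varieties under additional assumptions on the singularities \cite{Cad}. For reduced log smooth pairs with $\nu=0$, see Druel--Lo Bianco \cite{DLB}, whose theorem we use, and Iwai \cite{Iwa}.

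Theorem~\ref{main} assumes nothing about the lc centres, and it does not assume abundance. We do assume projectivity, so the non-algebraic part of \cite[Thm.~B]{CGG} is not covered.

\subsection*{Outline of the proof}
The inequality combines Miyaoka's use of the Harder--Narasimhan filtration with Simpson's Higgs sheaf $\Omega^1\oplus\sO$, as in \cite{IMM,Mul}. The idea of finding the Iitaka fibration through a Shafarevich map also comes from these papers.

The main new difficulty is that \eqref{eq:MY} only sees $X$ in codimension two. An lc centre can have any codimension, and its local fundamental group can be infinite. We pass to a model on which the non-klt locus is a divisor, and we show in Section~\ref{sec:boundary} that the consequences of equality spread to this divisor. After a finite cover, this produces a crepant log resolution. On it we prove that the period map is a fibre bundle.

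\section{Generalities on log canonical orbifolds}\label{sec:gen}

We usually omit pull-backs of divisors from the notation.

\subsection{Models and Chern classes}
A \emph{chart} of a pair $(W,\Delta_W)$ with standard coefficients is a smooth local cover, orbi-\'etale for the fractional part of $\Delta_W$, on which the preimage of $D:=\lfloor\Delta_W\rfloor$ has normal crossings. The logarithmic cotangent bundles of the charts form an orbifold bundle $\Omega$ with determinant $K_W+\Delta_W$.

\begin{defi}
A \emph{model} of $(X,\Delta)$ is a projective crepant birational morphism $\pi\colon(W,\Delta_W)\to(X,\Delta)$ such that every exceptional divisor has coefficient one, and charts exist over an open set $W^\circ$ whose complement has codimension at least three. We put
\[ \tilde c_2(X,\Delta)\cdot A^{n-2}:=c_2(\Omega)\cdot(\pi^*A)^{n-2},\qquad \tilde c_1^{\,2}(X,\Delta):=L^2, \]
where $c_2(\Omega)\in A_{n-2}(W)_\Q$ is Mumford's class, cf.~\cite[\S3.2]{CGG}.
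\end{defi}

Independence of the model is checked at the end of this section.

\begin{lem}\label{model}
There is a model such that $-D$ is $\Q$-Cartier and $\pi$-ample, the pair $(W,\Delta_W-\frac12D)$ is klt, and $W\setminus D=U$.
\end{lem}

\begin{proof}
Take a $\Q$-factorial dlt modification $(W_0,\Delta_0)$, and let $W$ be the log canonical model over $X$ of the klt pair $(W_0,\Delta_0-\frac12\lfloor\Delta_0\rfloor)$, see \cite{BCHM}. The first two properties hold by construction. Every contracted curve lies in $D$, which gives the third.

The local index one cover of $K_W+\Delta_W$ is orbi-\'etale for the fractional part. It underlies a klt pair, so it has quotient singularities in codimension two \cite[\S9]{GKKP}. On the resulting smooth covers the boundary is reduced and lc, hence has normal crossings in codimension two.
\end{proof}

We fix such a model. By a \emph{cover} of the pair we mean the normalization of $X$, and of $W$, in the finite cover of $U$ given by a finite index subgroup of $\piorb(U,\Delta)$, with the crepant boundary. A cover is again as in Setup~\ref{setup}. Its divisor $D$ is the support of an effective Cartier divisor and contains all lc centres, so the proof above still gives charts. The bundle $\Omega$ pulls back to the new $\Omega$, because the natural map between them has invertible determinant. Thus Chern numbers are multiplied by the degree.

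\subsection{A global cover and general surfaces}
Following Mumford, choose a finite Galois cover $\wh W\to W$, with group $G$, which over $W^\circ$ lifts locally to the charts. Let $\wh X$ be the normalization of $X$ in $\wh W$. Take an equivariant resolution $Z\to\wh W$ and an invariant snc divisor $D_Z$ such that $Z\setminus D_Z$ is finite \'etale over an open set $V\subset U_\reg\setminus\operatorname{supp}\Delta$. We are free to enlarge $Z$ and to shrink $V$.

Let $\sE\subset\Omega^1_Z(\log D_Z)$ be an invariant reflexive extension of the pull-back of $\Omega$. Saturated subsheaves of $\Omega$ correspond to invariant saturated subsheaves of $\sE$, and we denote both by the same letter.

Let $A$ be ample on $X$. A \emph{general surface for $A$} is a surface $S\subset Z$ obtained by choosing successively general members of $|k_1A|,\dots,|k_{n-2}A|$ on $Z$, with $1\ll k_1\ll\dots\ll k_{n-2}$ divisible. It is smooth and transverse to $D_Z$, and it maps into $W^\circ$. Up to a common positive factor, the Chern numbers of $\sE|_S$ are those of $(X,\Delta)$ against $A^{n-2}$. All this applies also to $(W,\Delta_W)$, which is its own model, and to an ample divisor on $W$.

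\begin{lem}\label{descent}
Let $F\subset\Omega$ be saturated. Suppose that $F|_S$ is a subbundle of $\sE|_S$ and that $c_1(F|_S)$ is numerically a multiple of $L$. Then, where $\pi$ is an isomorphism, $F$ is a subbundle of $\Omega$ outside a set of codimension three.
\end{lem}

\begin{proof}
The map to the Grassmann bundle defined by $F$ is regular along $S$. It is constant on the fibres of $Z\to\wh X$ contained in $S$, since $\det F$ is numerically trivial on them. It therefore descends to $\wh X$, and then to the charts, near the image of $S$. This image meets every subvariety of codimension two.
\end{proof}

\subsection{Positivity}
We use the following results.
\begin{itemize}
\item[(R)] \cite[Thm.~5.2, Cor.~5.4]{Lan} On a projective manifold of dimension $m$, let $P_1,\dots,P_{m-1}$ be nef with $P_1^2P_2\cdots P_{m-1}>0$. A torsion-free sheaf that is stable for $P_1\cdots P_{m-1}$ stays stable on every normal member of $|kP_1|$, $k\gg0$, on which it is torsion-free. Consequently Harder--Narasimhan (HN) and Jordan--H\"older filtrations restrict to general members of free subsystems.
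\item[(CP)] \cite[Thm.~1.3]{CP} For a projective log smooth lc pair with pseudoeffective log canonical divisor, every quotient of the orbifold cotangent bundle has nonnegative degree on movable classes. Equivalently, its determinant is pseudoeffective.
\item[(GT)] \cite[Thm.~C]{GT} For a projective lc pair with rational coefficients and ample log canonical divisor, the orbifold cotangent sheaf is semistable with respect to that divisor.
\item[(BG)] \cite{Mo06} On a log smooth projective surface, a stable torsion-free logarithmic Higgs sheaf $\sG$ satisfies $2\ch_2(\sG)\le c_1(\sG)^2/\rk\sG$.
\end{itemize}
In (BG) the polarization may be any nonzero nef rational class, since stability persists for nearby ample classes. Applying (BG) to the double dual shows that equality forces $\sG$ to be locally free.

\begin{lem}\label{gennef}
Let $E$ be $W$, or the normalization of a component of $D$, or a component of a general fibre of the map from such a normalization to its image in $X$. Every quotient of $\Omega|_E$ has nonnegative degree against products of nef divisors. In particular, $\Omega$ is nef on general complete intersection curves of large degrees in $E$, or in a finite cover of $E$.
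\end{lem}

\begin{proof}
By adjunction, $E$ carries a boundary $\Delta_E$ with standard coefficients such that $(E,\Delta_E)$ is lc and $K_E+\Delta_E=L|_E$. In codimension one on $E$, the residue and conormal sequences in the charts filter $\Omega|_E$ by trivial bundles and by the orbifold cotangent bundle of $(E,\Delta_E)$. Apply (CP) on a log resolution of this pair, with coefficient one on the exceptional divisors. The last assertion follows from (R).
\end{proof}

\begin{lem}\label{compare}
Let $\sE'\subset\Omega^1_Z(\log D_Z)|_S$ be locally free of rank $n$, with the same determinant as $\sE|_S$. Suppose that $\sE'$ is nef on the curves contracted by $S\to W$, and is contained in $\sE|_S$ at the generic points of all other curves. Then $\sE'=\sE|_S$.
\end{lem}

\begin{proof}
Let $R$ be the smallest divisor supported on contracted curves with $\sE'\subset\sE|_S(R)$. On each contracted curve $C$ we get a nonzero map from a nef bundle to $\sO_C(R)^{\oplus n}$, so $R\cdot C\ge0$. The negativity lemma gives $R\le0$. Hence $\sE'\subset\sE|_S$, and equality follows from the determinants.
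\end{proof}

Let $\sE'$ come from a second model. It is nef on all curves of $S$ contracted in $X$, by Lemma~\ref{gennef}, whose proof applies to any model. Moreover $\sE=\Omega^1_Z(\log D_Z)$ over the generic points of $D$. Lemma~\ref{compare} thus shows that $\tilde c_2(X,\Delta)\cdot A^{n-2}$ does not depend on the model.

\section{The Miyaoka--Yau inequality}

Write $s:=c_1^2-c_2=\frac12c_1^2+\ch_2$.

\subsection{Numerical dimension at most one}

\begin{prop}\label{small}
Let $M$ be ample on $W$, and let $Q$ be a quotient of $\Omega$ that is locally free outside codimension three. Assume that either
\begin{enumerate}
\item[(a)] $c_1(Q)\cdot M^{n-1}=0$, or
\item[(b)] $\nu=1$ and $Q=\Omega$.
\end{enumerate}
Then $s(Q)\cdot M^{n-2}\le0$. If equality holds, then outside codimension three $Q$ has a filtration by subbundles whose graded pieces $Q_j$ have the following property. On a general surface for $M$, the bundle $Q_j$ is polystable for some ample class, and
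\[ c_1(Q_j)\equiv(\rk Q_j)\,\mu_jL,\qquad \ch_2(Q_j)=0, \]
with $\mu_j\in\Q$. In case (a) all $\mu_j$ vanish. In case (b) the first one is positive.
\end{prop}

\begin{proof}
Put $P=M$ in case (a), and $P=L+tM$ with $t>0$ small and rational in case (b). Take the HN filtration of $Q$ on $Z$ for $P\cdot M^{n-2}$, and refine it to one with stable factors $\sG$. By Lemma~\ref{gennef} all slopes are nonnegative. In case (a) they are therefore zero.

In case (b) every step has nonnegative $P$-degree. Its $M$-degree is bounded above, and its $L$-degree is nonpositive and lies in a fixed discrete set. For small $t$, every step therefore has $L$-degree zero. In particular the HN filtration depends neither on the small number $t$ nor on $Z$.

Restrict to a general surface, using (R). The Hodge index theorem gives $c_1(\sG)^2\le0$ and $c_1(Q)^2\le0$. By (BG) we get $\ch_2(\sG)\le0$, and hence $s(Q)\le0$. If equality holds, every $\sG$ is locally free on the surface, has $\ch_2=0$, and has $c_1$ numerically zero in case (a) and proportional to $L$ in case (b).

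To obtain a $G$-invariant filtration, refine the HN filtration by successive socles. Each graded piece $Q_j$ contains a direct sum, of full rank, of saturated stable subsheaves of the same slope. Each summand occurs in a refinement as above. On the surface, the direct sum and $Q_j$ are thus locally free with numerically equal determinants, so they coincide. Lemma~\ref{descent}, applied to $(W,\Delta_W)$, shows that the steps are subbundles outside codimension three.
\end{proof}

If $\nu\le1$, then $\MY(X,\Delta)=-2(\nu+1)s(\Omega)$. Letting $M$ tend to $\pi^*A$ proves Theorem~\ref{ineq} in this case.

\subsection{Numerical dimension at least two}
Here $A=L+\ep H$, and degrees are taken against $L\cdot A^{n-2}$. Put $d:=\deg\Omega=L^2\cdot A^{n-2}>0$.

\begin{lem}\label{slope}
There is $\ep_0>0$ such that, for $\ep<\ep_0$, every subsheaf $F\subset\Omega$ of rank $r$ satisfies $\deg F\le\frac{r+1}{\nu+1}d$, with strict inequality if $r\ne\nu$.
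\end{lem}

\begin{proof}
Lemma~\ref{gennef} gives $\deg F\le d$, so we may assume $0<r<\nu$. Put $\xi=L-c_1(F)$ and $v=L^\nu\cdot H^{n-\nu}$. The numbers $\xi_j=\xi\cdot L^j\cdot H^{n-1-j}$ are nonnegative and have bounded denominators. We have
\[ \deg\xi=\sum_{j=1}^{n-1}\binom{n-2}{j-1}\ep^{n-1-j}\xi_j,\qquad d=\binom{n-2}{\nu-2}\ep^{n-\nu}v\,(1+O(\ep)), \]
and we must show $\deg\xi>\frac{\nu-r}{\nu+1}d$. If $\xi_j>0$ for some $j\ge\nu$, this holds for small $\ep$, uniformly in $F$.

Otherwise, add to $\Delta$ a general $\Q$-divisor in the class $tH$ and apply (GT). This gives $c_1(F)\cdot(L+tH)^{n-1}\le\frac rn(L+tH)^n$ for all rational $t>0$. Rewrite this in terms of $\xi$, divide by $t^{n-\nu}$ and let $t\to0$. The result is $\xi_{\nu-1}\ge\frac{\nu-r}{\nu}v$. Since $\frac1\nu>\frac1{\nu+1}$, the claim again holds uniformly for small $\ep$.
\end{proof}

\begin{prop}\label{large}
If $\nu\ge2$ and $\ep<\ep_0$, then \eqref{eq:MY} holds. In case of equality there is a saturated $F\subset\Omega$ of rank $\nu$ such that, on a general surface $S$ for $A$:
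\begin{enumerate}
\item $Q:=\sE/F$ is locally free, with $c_1(Q)\equiv0$ and $\ch_2(Q)=0$;
\item $F\oplus\sO_S$, with the Higgs field $\theta(a,f)=(0,a|_S)$, is a stable logarithmic Higgs bundle attaining equality in (BG).
\end{enumerate}
\end{prop}

\begin{proof}
Let $F$ be the first step of the HN filtration of $\sE$ at which $\deg F/(\rk F+1)$ is maximal, and call the maximum $\mu$. Then $0<\mu\le d/(\nu+1)$ by Lemma~\ref{slope}. Restrict to $S$ using (R), and rescale $d$ and $\mu$ so that $d=(L|_S)^2$. The line $y=\mu(x+1)$ supports the HN polygon and first touches it at $F$. So the stable factors $\sG$ of $Q$ have slopes in $[0,\mu]$.

A proper saturated Higgs subsheaf of $F\oplus\sO_S$ either has the form $F'\oplus\sO_S$ or lies in $\ker\theta$. In the first case its slope is less than $\mu$. In the second its slope is at most zero, since $\ker\theta\subset\bigoplus\sO_S(-k_iA)\oplus\sO_S$. Hence $F\oplus\sO_S$ is stable. By (BG) and the Hodge index theorem,
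\[ 2\ch_2(\sE|_S)\le\frac{(\deg F)^2}{(\rk F+1)d}+\sum_\sG\frac{(\deg\sG)^2}{(\rk\sG)d}\le\mu\le\frac d{\nu+1}. \]
This is \eqref{eq:MY}, because $\MY=c_1^2-2(\nu+1)\ch_2$. In case of equality, Lemma~\ref{slope} gives $\rk F=\nu$ and $\deg F=d$. Each $\sG$ then has degree zero, and equality in the Hodge index theorem and in (BG) gives the remaining assertions.
\end{proof}

This completes the proof of Theorem~\ref{ineq}.

\section{Harmonic metrics and period maps}

\subsection{From a surface to the whole variety}
A metric $h$ on a bundle, defined off a divisor $\{z=0\}$, has \emph{order zero} along it if $|z|^\delta h_0\lesssim h\lesssim|z|^{-\delta}h_0$ near a general point, for a smooth metric $h_0$ and every $\delta>0$. We recall two facts about log smooth projective pairs.
\begin{itemize}
\item[(H1)] A polystable logarithmic Higgs bundle with vanishing Chern classes has a pluriharmonic metric of order zero along the boundary \cite[Thm.~9.4]{Mo06}. On a curve, any two such metrics have the same Chern connection and the same adjoint $\theta^*$ \cite{Sim}.
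\item[(H2)] A local system on the open part is semisimple if and only if it has a tame, purely imaginary pluriharmonic metric. This metric is unique up to flat automorphisms. The associated Higgs bundle prolongs to a locally free parabolic logarithmic Higgs bundle, compatibly with restriction to transverse submanifolds \cite{Mo07}.
\end{itemize}
A harmonic bundle with nilpotent Higgs field is tame and purely imaginary.

\begin{prop}\label{harmonic}
Let $(\sH,\theta)$ be a $G$-equivariant reflexive logarithmic Higgs sheaf on $(Z,D_Z)$, locally free off $D_Z$, with $\theta$ nilpotent. Assume that its restriction to a general surface for $A$ is polystable for some ample class and has numerically vanishing Chern classes. Then $\sH$ has a $G$-invariant pluriharmonic metric on $Z\setminus D_Z$, of order zero along the divisors that dominate divisors of $X$. If $\sH$ is an equivariant system of Hodge sheaves, its grading can be made orthogonal.
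\end{prop}

\begin{proof}
For $n=2$ existence is (H1), so let $n\ge3$. By the Lefschetz theorem \cite[II.1.2]{GM}, the map $\pi_1(S\setminus D_Z)\to\pi_1(Z\setminus D_Z)$ is bijective, and the corresponding map for a general complete intersection curve is surjective. Thus (H1) on $S$ gives a semisimple local system on $Z\setminus D_Z$. Let $\sH'$ be the logarithmic Higgs bundle attached to it by (H2).

Drop the first hypersurface defining $S$ and add a new one of much larger degree. The old and new surfaces meet in a general curve. By uniqueness on this curve, they define the same local system. After $n-2$ such steps we may assume that $S$ is also general with respect to $\sH'$. By (H2), $\sH'|_S\cong\sH|_S$ as logarithmic Higgs bundles, and the parabolic structure is trivial along the divisors meeting $S$.

Let $Z^*$ be the locus where $Z\to\wh X$ is an isomorphism. The sheaf $\mathscr Hom(\sH',\sH)|_{Z^*}$ extends to a reflexive sheaf $\mathscr K$ on $\wh X$. By the lemma of Enriques--Severi--Zariski, our isomorphism lifts to some $\phi\in H^0(\wh X,\mathscr K)$. It is invertible in codimension one, since $A$ is ample, and hence on $Z^*$. The commutators $[\theta,\phi']$, for $\phi'\in H^0(\wh X,\mathscr K)$, form a finite-dimensional space of $\mathscr K$-valued $1$-forms. Pull-back to a general $S$ is injective on this space, so $[\theta,\phi]=0$. Now transport the metric by $\phi$.

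General curves lie in $Z^*$ and realize a dense set of tangent directions. So by (H1) any two metrics of the required kind have the same Chern connection and the same $\theta^*$. We may therefore average over $G$, and over the circle action defined by a Hodge grading.
\end{proof}

\subsection{Period maps near a divisor}
Let $F\subset\Omega$ be saturated of rank $r$. A \emph{period map for $F$} is a holomorphic map $p\colon\wt V\to\B^r$, equivariant for some $\rho\colon\pi_1(V)\to\mathrm{PU}(r,1)$, whose codifferential identifies $p^*\Omega^1_{\B^r}$ with $F$. We also use Siegel coordinates, in which $\B^r=\{(\tau,w):\operatorname{Im}\tau>|w|^2\}$. The maps $(\tau,w)\mapsto(\tau+\ell,w)$ with $\ell$ real are the \emph{vertical translations}. The next lemma is the nilpotent orbit theorem for the ball.

\begin{lem}\label{local}
Let $p$ be a multivalued holomorphic map from a polydisc minus $\{z=0\}$ to $\B^r$, with monodromy in $\mathrm{PU}(r,1)$. There are $\beta_j\in[0,1)$ and holomorphic functions $u_j$ on the polydisc such that one of the following holds.
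\begin{enumerate}
\item[(e)] In suitable ball coordinates $p_j=z^{\beta_j}u_j$, and locally $p$ takes values in a compact subset of $\B^r$.
\item[(p)] In suitable Siegel coordinates $w_j=z^{\beta_j}u_j$ and $\tau=\frac\ell{2\pi i}\log z+u_0$, with $\ell>0$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Schwarz lemma the monodromy has translation length zero. If it is elliptic, diagonalize it. Then $z^{-\beta_j}p_j$ is single-valued and $o(|z|^{-1})$, hence holomorphic. The maximum principle gives $|p|<1$ on $\{z=0\}$.

If the monodromy is parabolic, it is conjugate to
\[ (\tau,w)\mapsto(\tau+\ell+2i\langle w,a\rangle+i|a|^2,\ Rw+a), \]
with $R$ diagonal unitary and $Ra=a$. The Schwarz lemma for $\tau$ gives $|w|^2<|\tau|\lesssim-\log|z|$ on sectors. The function $\langle w,a\rangle-\frac{|a|^2}{2\pi i}\log z$ is single-valued of logarithmic growth, hence bounded. This forces $a=0$. Removing singularities as before gives (p), and $\ell>0$ because $\operatorname{Im}\tau>0$.
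\end{proof}

We call a period map \emph{regular} along a prime divisor of $W$ if, in a chart at a general point of it, all $\beta_j$ vanish and the forms $dp_j$, respectively $d\tau$ and $dw_j$, are a frame of $F$. Type (p) then occurs only along $D$, since $d\tau$ has a pole. If $p$ is regular along all divisors of $X$, then $\rho$ factors through $\piorb(U,\Delta)$, and by Hartogs' theorem $p$ is holomorphic in all charts of $U$.

Fix the curvature form $\Theta$ of a smooth metric on $L$.

\begin{cor}\label{metrics}
In the equality cases the following hold.
\begin{enumerate}
\item Each $Q_j$ of Proposition~\ref{small} has a metric with curvature $\mu_j\Theta\otimes\mathrm{id}$ that is smooth in the charts of $W$ outside codimension two.
\item In case (b) of Proposition~\ref{small}, the first step $F$ of the filtration has a period map that is regular along all divisors of $W$.
\item The sheaf $F$ of Proposition~\ref{large} has a period map that is regular along all divisors of $X$.
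\end{enumerate}
\end{cor}

\begin{proof}
Fix a $\Q$-divisor representing $L$. Choose $Z$ so ramified that the finitely many rational multiples of it used below become integral. For (1), apply Proposition~\ref{harmonic} on $(W,\Delta_W)$ to the reflexive hull of $Q_j(-\mu_jL)$, with $\theta=0$. A flat metric of order zero extends smoothly across a divisor.

In (2) and (3) write $c_1(F|_S)\equiv\lambda L$ and $r=\rk F$, and take $\sH=(F\oplus\sO_Z)(-\frac\lambda{r+1}L)$ with the Higgs field of Proposition~\ref{large}. Its Chern classes vanish on $S$. In (2), $F|_S$ is semistable of positive slope, so $\sH|_S$ is stable by the argument given there. Proposition~\ref{harmonic} makes $\sH$ a complex variation of Hodge structure of type $(r,1)$, which descends to $V$. Its period map is a period map for $F$.

The hyperbolic metric on $F$ has order zero along the divisors in question. The forms $z^{-\beta_j}dp_j$, respectively $z^{-\beta_j}dw_j$, are meromorphic sections of $F$ with hyperbolic norm $|z|^{-\beta_j}$ up to powers of $\log|z|$. So $\beta_j$ is an integer, hence zero. By the same comparison, the forms in the definition of regularity and their wedge product have neither a zero nor a pole along the divisor.
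\end{proof}

\section{Propagating equality to the boundary}\label{sec:boundary}

\begin{prop}\label{structure}
Assume that equality holds in \eqref{eq:MY}. Outside a subset of codimension three in $W$ there is a filtration $F=F_0\subset F_1\subset\dots\subset F_l=\Omega$ by subbundles such that:
\begin{enumerate}
\item each $Q_j=F_j/F_{j-1}$ has a metric as in Corollary~\ref{metrics}(1), with $\mu_j=0$ unless $\nu=1$;
\item $F=0$ if $\nu=0$, and otherwise $F$ has rank $r\ge\nu$ and a period map that is regular along all divisors of $W$.
\end{enumerate}
\end{prop}

The proof takes three steps. Choose a rational $\delta>0$ such that $M:=A-\delta D$ is ample on $W$. We use the identity
\begin{equation}\label{eq:tel}
A^k=M^k+\delta\,D\cdot\sum_{i=0}^{k-1}A^i\cdot M^{k-1-i}.
\end{equation}
In Steps 1 and 2 we assume $\nu\ge2$, take $F$ from Proposition~\ref{large}, and put $Q=\Omega/F$.

\subsection*{Step 1: The first Chern class of $Q$}
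We have $c_1(Q)\cdot A^{n-1}=0$. Multiply \eqref{eq:tel}, for $k=n-1$, by $c_1(Q)$. All terms on the right are nonnegative by Lemma~\ref{gennef}, so all vanish. A multilinear form that is nonnegative on nef classes and vanishes on $(M,\dots,M)$ is zero. Hence
\begin{equation}\label{eq:c1}
c_1(Q)\cdot M^{n-1}=0,\qquad c_1(Q)\cdot E\cdot M_1\cdots M_{n-2}=0
\end{equation}
for every component $E$ of $D$ and all $\Q$-Cartier divisors $M_i$.

On a general complete intersection curve in the normalization of $E$, the sheaf $Q$ has degree zero, and its torsion-free quotient has nonnegative degree. So it has no torsion, and $Q$ is locally free along this curve. Together with Lemma~\ref{descent}, this shows that $F$ is a subbundle outside codimension three in $W$. We shrink $W^\circ$ accordingly.

\subsection*{Step 2: The period map is regular along $D$}
Let $p$ be given by Corollary~\ref{metrics}(3). At a general point of a component $E$ of $D$, the forms of Lemma~\ref{local} are $z^{\beta_j}$ times holomorphic sections of $F$. Let $n_E\ge\sum\beta_j$ be the order of their wedge product in $\det F$. Then $p$ is regular along $E$ exactly when $n_E=0$. The effective real divisor $N=\sum n_EE$ is therefore $\pi$-exceptional.

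Suppose $N\neq0$ and put $e=\dim\pi(\operatorname{supp}N)\le n-2$. Cut $W$ by $e$ general members of a multiple of $A$, and then by $n-2-e$ general members of large multiples of $M$. We get an orbifold surface $\Sigma\subset W^\circ$, on which $A^2>0$, $A\cdot N=0$ and $N\ne0$. Thus $N^2<0$ on $\Sigma$.

Let $\omega\ge0$ be the Chern form of the hyperbolic metric on $\det F$. By the Schwarz lemma, $\omega$ is bounded in the charts by a Poincar\'e metric along $D$. The local weights of the metric are then plurisubharmonic and bounded above, so they extend across $D$, and $c_1(F)=[\omega]+N$ on $\Sigma$. By \eqref{eq:c1} we have $c_1(F)\cdot N=L\cdot N=0$ on $\Sigma$. It follows that
\begin{equation}\label{eq:pos}
[\omega]\cdot C>0\quad\text{for some component $C$ of $N|_\Sigma$.}
\end{equation}

Away from finitely many points of $C$, Lemma~\ref{local} shows that $\omega$, written in a logarithmic frame, converges locally uniformly as $z\to0$ to a form $\omega_C$ on $C$. In case (p), $\omega_C=0$. In case (e), $\omega_C$ is the pull-back of the hyperbolic form by the multivalued map $p|_{z=0}$. We claim that
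\[ [\omega]\cdot C=\int_C\omega_C. \]
Let $u=\log|s_C|^2$ for a smooth metric on $\sO(C)$, so that $dd^cu=[C]-\eta$ with $\eta$ smooth. Let $\chi$ be smooth and convex, constant on $(-\infty,-1]$ and equal to the identity on $[1,\infty)$. The smooth forms
\[ \eta+dd^c\chi(u+k)=(1-\chi'(u+k))\,\eta+\chi''(u+k)\,du\wedge d^cu \]
represent $C$. Integrate them against $\omega$ and let $k\to\infty$. The first term contributes zero in the limit. Away from the finitely many points, the second gives the integral of $\omega_C$. By the Poincar\'e bound, a bidisc of radius $\exp(-K)$ about one of these points contributes $O(1/K)$, uniformly in $k$. This proves the claim.

By \eqref{eq:pos} we are in case (e), with $\omega_C\neq0$. The section $dp$ of $\Omega\otimes p^*T_{\B^\nu}$ then has a nonzero holomorphic limit on $C$ minus a finite set, and this limit is bounded by the Schwarz lemma. The curve $C$ is a general complete intersection in a general fibre of some $E\to\pi(E)$. By Lemma~\ref{gennef}, $\Omega|_C$ is nef, of degree $L\cdot C=0$. After replacing $C$ by a smooth finite cover, it thus has metrics of arbitrarily small curvature. Since the ball has negative bisectional curvature, we obtain
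\[ dd^c\log\|dp\|^2\ge c\,\omega_C-\ep'\omega_0, \]
where $c>0$ and the K\"ahler form $\omega_0$ are fixed and $\ep'>0$ is arbitrary. The inequality persists across the finite set, because $\|dp\|$ is bounded. Integration gives $\int_C\omega_C=0$, a contradiction. Hence $N=0$.

\subsection*{Step 3: The second Chern class}
If $\nu\le1$, put $Q=\Omega$. Put $\Lambda=L$ if $\nu=1$, and $\Lambda=0$ otherwise. In all cases $\Lambda^2\equiv0$, and $c_1(Q)$ has the same degree as $\Lambda$ on complete intersection curves in the components of $D$.

Since $W$ may have no charts at points of codimension two in $D$, we cannot simply restrict $c_2(Q)$ to $D$. We run Bogomolov's symmetric power argument on a non-reduced surface instead.

\begin{lem}\label{bog}
If $n\ge3$ and $M_1,\dots,M_{n-3}$ are nef on $W$, then $s(Q)\cdot D\cdot M_1\cdots M_{n-3}\le0$.
\end{lem}

\begin{proof}
We may assume that the $M_i$ are ample and that $q=\rk Q>0$. Write $\alpha=M_1\cdots M_{n-3}$ and fix $P=\Lambda+tM$ with $t>0$ rational. Let $T\subset\wh W$ be a normal threefold cut out by general members of large multiples of the $M_i$. Let $D_T$ be a Cartier multiple of the pull-back of $D$. The sheaf $Q|_T$ is locally free on the complement $T^\circ$ of a finite set. Let $\mathscr S_m$ be the restriction to $D_T$ of the reflexive extension of $\Sym^mQ|_{T^\circ}$. It has no embedded points.

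Write $D_T\sim H_1-H_2$ with general very ample $H_i\subset T^\circ$. The restriction sequences give
\begin{align*}
\chi(\mathscr S_m)&=\chi(H_1,\Sym^mQ)-\chi(H_2,\Sym^mQ(H_2-H_1))\\
&=\frac{m^{q+1}}{(q+1)!}\,s(Q)\cdot D_T+O(m^q).
\end{align*}
On the other hand, with $D_T^\circ=D_T\cap T^\circ$, Serre duality in top degree gives
\[ \chi(\mathscr S_m)\le h^0(D_T^\circ,\Sym^mQ)+h^0(D_T^\circ,\Sym^mQ^*\otimes\omega_{D_T}). \]

Let $C\subset D_T^\circ$ be cut out by a general member of $|kP|$, with $k\gg0$. Let $C_a$ be the normalizations of its components and $d_a$ their multiplicities. By Lemma~\ref{gennef}, $Q|_{C_a}$ is nef. So the maximal slopes of $\Sym^mQ$ and $\Sym^mQ^*$ on $C_a$ are at most $m\,\Lambda\cdot C_a$.

Filter the two spaces of sections by the order of vanishing along $C$. By purity, only the zero section vanishes to infinite order. The pure sheaves $\sO_C$ and $\omega_{D_T}|_C$ have filtrations whose quotients embed into line bundles on the $C_a$, with $C_a$ occurring $d_a$ times. On a smooth curve, $h^0\le\rk\cdot\max(0,\mu_{\max}+1)$. Each of the two spaces therefore has dimension at most
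\[ \binom{m+q-1}{q-1}\sum_ad_a\sum_{j\ge0}\max\bigl(0,\ m\,\Lambda\cdot C_a-jk\,P\cdot C_a+O(1)\bigr). \]
Compare the coefficients of $m^{q+1}$ and cancel the degrees of the cover and of the hypersurfaces. We find
\[ s(Q)\cdot D\cdot\alpha\le q(q+1)\sum_{E\subset D}\frac{(\Lambda\cdot P\cdot E\cdot\alpha)^2}{P^2\cdot E\cdot\alpha}. \]
Since $\Lambda^2\equiv0$, the right-hand side tends to zero with $t$.
\end{proof}

Equality in \eqref{eq:MY} gives $s(Q)\cdot A^{n-2}=0$, by Proposition~\ref{large}(1) if $\nu\ge2$. Now \eqref{eq:tel}, Lemma~\ref{bog} and Proposition~\ref{small} yield
\[ 0=s(Q)\cdot A^{n-2}\le s(Q)\cdot M^{n-2}\le0. \]
So $Q$ is in the equality case of Proposition~\ref{small}. Proposition~\ref{structure} follows from Corollary~\ref{metrics} and Step 2. \qed

\section{Uniformization of minimal pairs}

We prove the implication (1) $\Rightarrow$ (3) of Theorem~\ref{main} in four steps. Steps 1 and 3 are void if $\nu=0$. The data of Proposition~\ref{structure} pull back to covers, so we pass to covers without changing notation.

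Every finitely generated linear group has a neat subgroup of finite index \cite[Thm.~6.11]{Rag}. Subgroups of neat groups are torsion-free and have connected Zariski closure.

\subsection*{Step 1: The fibres of the period map are algebraic}
After a cover, the image of $\rho$ is neat. Then $\rho$ is a representation of $\pi_1(U_\reg)$. Its Zariski closure in $\mathrm{PGL}_{r+1}(\CC)$ is semisimple. Indeed, the local system underlying our variation of Hodge structure is semisimple by (H2). On any finite \'etale cover of $V$, the Hodge components of a flat endomorphism are flat, by the theorem of the fixed part. They commute with $\theta$ and $\theta^*$, and so they are scalar because $p$ has rank $r$. The connected monodromy group is thus irreducible, which proves the assertion.

We use the following result of Cadorel, Deng and Yamanoi \cite[Cor.~B]{CDY}. Consider a Zariski dense representation of the fundamental group of a normal quasi-projective variety into a semisimple group. After a finite \'etale cover and a proper birational modification, it is pulled back by a dominant morphism $g$, with connected general fibres, from a variety $T$ of log general type.

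We apply this to $U_\reg$ and pass to the corresponding cover. On a general fibre of $g$ the map $p$ is single-valued and bounded, hence constant. Therefore $\dim T\ge r$.

Take a log resolution $W_1$ of $(W,\Delta_W)$ on which $g$ extends to a morphism to a log smooth compactification $(\ol T,D_T)$ of a resolution of $T$. With coefficient one on the exceptional divisors, the log canonical divisor of $W_1$ is $L+R$, where $R\ge0$ is exceptional. The orbifold cotangent bundle contains $g^*\Omega^1_{\ol T}(\log D_T)$. By (CP), $\Psi=L+R-g^*H_T$ is pseudoeffective for some ample $\Q$-divisor $H_T$. For the negative parts of the divisorial Zariski decompositions \cite[Ch.~III]{Nak} we have $R=N_\sigma(L+R)\le N_\sigma(\Psi)$. So $L-g^*H_T$ is pseudoeffective. As $L$ and $g^*H_T$ are nef, this gives $\dim T\le\nu$. Hence
\[ r=\dim T=\nu. \]

Suppose $\nu=1$. The pseudoeffectivity just shown gives $L\cdot g^*H_T\cdot M_1^{n-2}=0$ for $M_1$ ample on $W_1$. By the Hodge index theorem, $L$ is numerically a positive rational multiple of a fibre of $g$. So $g$ descends to $W$, and it maps $U$ into $T$. The hyperbolic curve $T$ has connected \'etale covers of every degree. After such a base change we have $\mu_jL\equiv L_j$, where $L_j$ is the pull-back of an integral divisor on $\ol T$. If $\nu\ne1$, put $L_j=0$.

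\subsection*{Step 2: There is a crepant log resolution}
The bundle $\bigoplus Q_j(-L_j)$ is Hermitian flat in the charts outside codimension two. Let $\sigma$ be its monodromy. Pass to a cover, Galois over the original pair, on which $\rho$ and $\sigma$ have neat images.

At a general point of a fractional component of $\Delta_W$, the finite isotropy group now acts trivially on the fibres of $F$ and of all $Q_j$. It acts faithfully on the fibre of $\Omega$, so it is trivial. Thus $\Delta_W=D$, and our cover of $U$ is orbi-\'etale. From now on we regard $\Omega=\Omega^{[1]}_W(\log D)$, the $F_j$ and the $Q_j$ as reflexive sheaves on $W$.

The regional orbifold fundamental group of a germ of a klt pair is finite \cite{Bra}, and it has an abelian normal subgroup of index at most a constant $c(n)$ \cite{BFMS}. The finiteness shows that $\sigma$ extends to a local system on $W$. Hence the $Q_j$ are locally free.

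We claim that $F$ is locally free too. Let $O$ be a small conical neighbourhood of a point of $W$, and let $\Gamma_O=\rho(\pi_1(O_\reg\setminus D))$. Let $D'$ be an effective Cartier divisor with support $D$. For divisible $m$, the pair $(W,D-\frac1mD')$ is klt with standard coefficients. Every finite quotient of $\Gamma_O$ is a quotient of the regional group of such a pair, so it has an abelian subgroup of index at most $c(n)$. Since $\Gamma_O$ is finitely generated and residually finite, it is virtually abelian. Since it is neat, it is abelian.

By regularity, the loops around the components of $D$ map to vertical translations, possibly trivial. They commute, so the nontrivial ones have a common fixed point. They generate a subgroup of finite index, because $\pi_1(O_\reg)$ is finite. By neatness, all of $\Gamma_O$ consists of vertical translations.

If $\Gamma_O$ is trivial, $p$ extends to a holomorphic map $O\to\B^\nu$. Otherwise, take Siegel coordinates with the fixed point at infinity. The $w_j$ then extend holomorphically to $O$, and $d\tau$ is single-valued. In either case the forms $dp_j$, respectively $d\tau$ and $dw_j$, are a frame of $F$ in codimension one, hence on $O$. This proves the claim.

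The sequences $0\to F_{j-1}\to F_j\to Q_j\to0$ are exact outside a set of codimension three. As $W$ is Cohen--Macaulay, the second local cohomology of a locally free sheaf along this set vanishes. By induction the sequences are exact everywhere, and $\Omega$ is locally free.

We finish with the usual argument for the Lipman--Zariski problem. Let $h\colon Y\to W$ be the functorial log resolution of $(W,D)$, and let $D_Y$ be the strict transform of $D$ plus the reduced exceptional divisor. Logarithmic vector fields lift \cite[Cor.~4.7]{GKK}, so there is a map $h^*\Omega^*\to T_Y(-\log D_Y)$. Its determinant has divisor $h^*(K_W+D)-(K_Y+D_Y)$, which is $\le0$ since the pair is lc. This divisor is therefore zero, and
\[ \Omega^1_Y(\log D_Y)=h^*\Omega. \]
No exceptional divisor lies over the klt locus. So $U=Y\setminus D_Y$ is smooth.

\subsection*{Step 3: $U$ fibres over a ball quotient}
The map $p\colon\wt U\to\B^\nu$ is a submersion. Choose a smooth metric on $T_Y(-\log D_Y)$, and call a vector \emph{horizontal} if it is orthogonal to the annihilator of the subbundle $F$. Let $\psi=-\log|s_{D_Y}|^2$, normalized so that $\psi\ge1$. Near a point of $Y$ where Siegel coordinates are used, $w$ is bounded. Also $\operatorname{Im}\tau\lesssim\psi$, since $d\tau$ is a logarithmic form. Up to a constant, the hyperbolic metric is
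\[ \frac{|d\tau-2i\langle dw,w\rangle|^2}{4y^2}+\frac{|dw|^2}y,\qquad y=\operatorname{Im}\tau-|w|^2. \]
By compactness of $Y$, every horizontal vector $v$ thus satisfies
\[ |d\psi(v)|\lesssim|v|\lesssim\psi\,|dp(v)|_{\mathrm{hyp}}. \]
By Gronwall's lemma, the horizontal lift of a compact path in $\B^\nu$ has bounded speed and stays over a compact subset of $U$. So all paths lift, and $p$ is a differentiable fibre bundle. Its fibres are connected, since $\B^\nu$ is simply connected.

Let $\Gamma$ be the image of $\rho$. The leaves of the foliation $\ker dp$ on $U$ correspond to the orbits of $\Gamma$. The closure in $U$ of an irreducible component of a general fibre of $g$ is a closed leaf. So the orbit $\Gamma x$ is closed and discrete for a dense set of points $x$. An isometry is determined by its values on a suitable finite subset of these points, so $\Gamma$ is discrete. We obtain a manifold $B=\B^\nu/\Gamma$ and a fibre bundle $f\colon U\to B$.

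A general $\nu$-dimensional complete intersection in $Y$ meets the general leaf inside $U$, so it maps onto a set of full measure in $B$. Its volume for the pulled back hyperbolic form is finite, by the Schwarz lemma. Hence $\Gamma$ is a lattice.

Let $(\ol B,D_B)$ be the smooth projective toroidal compactification \cite{Mok}. At a cusp its local coordinates are $(\exp(2\pi i\tau/\ell_0),w)$, where $\ell_0>0$ generates the vertical translations in $\Gamma$. Locally on $Y$ we have $\tau=\sum\frac{\ell_j}{2\pi i}\log z_j+(\text{holomorphic})$, with $\ell_j\in\ell_0\mathbb Z_{\ge0}$. So $f$ extends to a morphism $Y\to\ol B$. Since $F$ is a subbundle, the restriction $Y_B\to B$ is a smooth projective family of snc pairs.

\subsection*{Step 4: The fibres}
On a fibre $Y_x$ the $L_j$ are trivial, so $\Omega^1_{Y_x}(\log D_Y)$ is filtered by the Hermitian flat bundles $Q_j$. It is thus numerically flat. By Druel and Lo Bianco \cite[Cor.~1.7]{DLB}, a projective snc pair with this property is a locally trivial bundle of smooth toric pairs over a finite \'etale quotient $\cA_x$ of an abelian variety.

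The cotangent bundle of $\cA_x$ and the relative logarithmic cotangent bundle of $Y_x\to\cA_x$ are flat with finite monodromy. For the latter, the monodromy is given by the action on the fan. By uniqueness of Jordan--H\"older factors, the direct sum of these two representations is $\sigma|_{\pi_1(Y_x)}$. Its image is torsion-free, hence trivial. So $\cA_x$ is an abelian variety, and the monodromy on the fan is trivial.

The relative Albanese map $Y_B\to\cA$ restricts to $Y_x\to\cA_x$ on each fibre. Here $\cA\to B$ is a projective torsor under an abelian scheme. Such a torsor is torsion, so it has a section after a finite \'etale base change. Smooth complete toric pairs are rigid, since their logarithmic tangent bundle is trivial and $H^1(\sO)=0$. So $Y_B\to\cA$ is a locally trivial bundle of toric pairs. Its monodromy on the fan is finite, and trivial along the fibres of $\cA\to B$. After a further base change it is trivial, and then $U\to\cA$ is a principal $(\CC^*)^k$-bundle.

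If $\nu\ge2$, the determinant of the Hodge bundle of $\cA$ pulls back on $Y_B$ to $\det(\Omega/F)$, which is numerically trivial. So the moduli map of $\cA$ is constant on complete curves in $B$. Two general points are joined by such a curve, because the minimal compactification of $B$ adds finitely many points \cite{Mok}. Hence $\cA$ becomes constant after a finite \'etale base change.

These base changes can be dominated by one defined by a normal subgroup of the original image of $\rho$. The total cover then remains Galois, and (3) is proved. \qed

\section{Characterization of the equality case}

The implication (2) $\Rightarrow$ (1) is trivial. We now assume (3), and prove (2) and the last assertions of Theorem~\ref{main}. We may pass to covers, so let $U=U'$ with $\Gamma$ neat.

\subsection{A good compactification}
There is a log smooth compactification $\ol\cA$ of $\cA$, log smooth over $(\ol B,D_B)$, whose relative logarithmic cotangent bundle is pulled back from a nef bundle $\mathbb E$ on $\ol B$. If $b\ne1$, take the product, with $\mathbb E$ trivial. If $b=1$, an isogeny and a base change provide a principal polarization and a level structure. We then pull back the family of \cite[Thm.~VI.1.1]{FC} and resolve toroidally. In this case $\mathbb E$ is the extended Hodge bundle.

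Extend the $k$ line bundles that define $U\to\cA$ to $\ol\cA$, and let $\ol U$ be the associated $(\mathbb P^1)^k$-bundle. Its logarithmic cotangent bundle $\Omega'$ has a filtration whose graded pieces are the pull-backs of
\[ \Omega^1_{\ol B}(\log D_B),\qquad\mathbb E,\qquad\sO^{\oplus k}. \]
The first of these is nef \cite{Cad21}, so $\Omega'$ is nef. The divisor $L'=\det\Omega'$ is the pull-back of $K_{\ol B}+D_B+\det\mathbb E$, which is big and semiample. Moreover
\begin{equation}\label{eq:prop}
2(b+1)c_2(\Omega')-b\,c_1(\Omega')^2\equiv0.
\end{equation}
For $b\le1$ this holds for dimension reasons. For $b\ge2$ it is Hirzebruch--Mumford proportionality \cite{Mum}.

\subsection{Comparison with $X$}
On a common log resolution of $W$ and $\ol U$ that is an isomorphism over $U$, the log canonical divisor is $L+R=L'+R'$. Here $R$ and $R'$ are effective, and exceptional over $W$ and $\ol U$ respectively. As $L$ and $L'$ are nef, the negativity lemma gives $R=R'$. So $L=L'$. In particular $L$ is semiample and $b=\nu$.

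Choose $Z$ to dominate $\ol U$, and let $S$ be a general surface for any ample $A'$. The pull-back of $\Omega'$ to $S$ is nef and has the same determinant as $\sE|_S$. It lies in $\sE|_S$ along the curves not contracted in $W$, because logarithmic forms pull back to logarithmic forms. Lemma~\ref{compare} identifies the two bundles, and \eqref{eq:prop} gives (2).

\subsection{The universal cover}
The universal cover of $\cA$ is the total space of its relative Lie algebra, pulled back to $\B^\nu$. By the Oka--Grauert principle this is $\B^\nu\times\CC^{n-\nu-k}$, and the pull-back of $U\to\cA$ to this space is trivial. So the universal cover of $U$ is $\B^\nu\times\CC^{n-\nu}$. Theorem~\ref{main} is proved. \qed

\end{document}
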